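\documentclass[12pt,leqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\g}{\mathfrak g}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
\def\<{\langle}
\def\>{\rangle}

\title[Twisted polygons and symmetric subgroups]
{Twisted polygons in buildings and saturation for symmetric subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected complex reductive group and let $H$ be the identity component of the fixed point group of a semisimple automorphism $\theta$, for instance a symmetric subgroup. We prove a saturation theorem for the restriction of representations from $G$ to $H$. The saturation factor is explicit and always divides $60$. For symmetric subgroups of classical groups, spin groups included, it divides $2$, and this is best possible. The proof takes place in the vectorial building of $G$ over a function field. We construct there a polygon which closes up after an application of $\theta$, and we obtain the required invariant as an eigenvalue of an operator attached to the polygon.
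\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over $\CC$, with center $Z$ and Lie algebra $\g$. Let $\theta$ be an automorphism of $G$ which is \emph{semisimple}, that is, diagonalizable on $\g$. Then $H=(G^\theta)^\circ$ is a connected reductive group. When $\theta$ is an involution, $H$ is called a \emph{symmetric subgroup}. Write $V_\la$ and $V^H_\mu$ for the irreducible representations of $G$ and $H$ with highest weights $\la$ and $\mu$. This paper concerns the vanishing of the branching multiplicities
$$
r_\la(\mu)=\dim {\rm Hom}_H(V^H_\mu,V_\la).
$$

The pairs $(\la,\mu)$ with $r_\la(\mu)\ne0$ form a finitely generated semigroup \cite{E}, and the cone which it spans is described by explicit inequalities \cite{BS}. The saturation problem asks how far the semigroup is from the cone. Call $(\la,\mu)$ \emph{admissible} if $Z\cap H$ acts on $V_\la$ and on $V^H_\mu$ by the same character. A positive integer $k$ is a \emph{saturation factor} for $(G,H)$ if, for all admissible pairs,
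$$
r_{N\la}(N\mu)\neq0 \hbox{ for some } N\ge1\quad\Longrightarrow\quad r_{k\la}(k\mu)\ne0 .
$$
Finite generation shows that some factor exists, but gives no bound for it. Indeed, for arbitrary reductive subgroups there is no bound even in ${\rm GL}_3$; see section \ref{sharp}. Our purpose is to show that for the subgroups $(G^\theta)^\circ$ there is a small factor, independent of the rank.

Suppose first that $\g$ is simple. Then $\theta$ induces a permutation of the simple roots $\al_i$. Write the highest coroot as $\sum_i n_i\al_i^\vee$ and set
\begin{equation}\label{defa}
a(G,\theta)=\max_O\ \sum_{i\in O}n_i,\qquad
k(G,\theta)={\rm lcm}\bigl(1,2,\dots,a(G,\theta)\bigr),
\end{equation}
where $O$ runs over the orbits of this permutation. In general we equip each simple ideal of $\g$ with the least power of $\theta$ which preserves it, let $a(G,\theta)$ be the largest of the resulting numbers (or $1$ if $G$ is a torus), and define $k(G,\theta)$ as before. The values are listed in Table \ref{table}. A left superscript gives the order of the permutation when it is nontrivial.

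\begin{table}[h]
\caption{The constants $a(G,\theta)$ and $k(G,\theta)$}\label{table}
\begin{tabular}{|l|c|c|}
\hline
type of $(G,\theta)$ & $a(G,\theta)$ & $k(G,\theta)$\\
\hline
$A_n$ & 1 & 1\\
$B_n,\ C_n,\ D_n,\ {}^2A_n,\ {}^2D_n$ & 2 & 2\\
$G_2,\ E_6,\ {}^3D_4$ & 3 & 6\\
$F_4,\ E_7,\ {}^2E_6$ & 4 & 12\\
$E_8$ & 6 & 60\\
\hline
\end{tabular}
\end{table}

Our main result is the following special case of Theorem \ref{main}.

\begin{theorem}\label{intro}
The number $k(G,\theta)$ is a saturation factor for $(G,H)$. If $\g$ is simple, $(\la,\mu)$ is admissible and $r_{N\la}(N\mu)\ne0$ for some $N\ge 1$, then $r_{a\la}(a\mu)\neq0$ for some $a$ with $1\le a\le a(G,\theta)$.
\end{theorem}

Reading the table for involutions gives:

\begin{cor}\label{symmetric}
The number $60$ is a saturation factor for every symmetric pair. If the simple factors of $G$ are of classical type, then $2$ is a saturation factor for every symmetric subgroup of $G$.
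\end{cor}

The factor $2$ cannot be lowered for the split symmetric pairs of types $A_n$ ($n\geq2$), $B_n$ ($n\ge3$) and $D_n$ ($n\ge4$). We do not claim that our factors are the least possible for the exceptional pairs.

\medskip
We now describe the earlier results on this problem. Most of them concern the diagonal subgroup of $G\times G$, that is, tensor products. Knutson and Tao \cite{KT} proved saturation in type $A$. Kapovich and Millson \cite{KM} obtained the factor $k_R^2$ in all types, where $k_R$ is the least common multiple of the coefficients of the highest root. Better factors for classical groups are due to Belkale and Kumar \cite{BK}, Sam \cite{Sa}, and Hong and Shen \cite{HS}, and the recent preprint \cite{O} obtains the factor $1$ in type $D$. Haines, Kapovich and Millson \cite{HKM} extended the factor $k_R^2$ to Levi subgroups. Diagonal and Levi subgroups are both of the form $(G^\theta)^\circ$, and for them $k(G,\theta)=k_R$.

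Outside these two families, results have been obtained one pair or series at a time. Pasquier and Ressayre \cite{PR} proved saturation for ${\rm Spin}_{2n-1}\subset{\rm Spin}_{2n}$, for ${\rm Sp}_{2n}\subset{\rm SL}_{2n}$ with $n\le5$, and for four further pairs, among them $F_4\subset E_6$ and ${\rm Spin}_9\subset F_4$; see also the polyhedral models of Fei \cite{F}. For those pairs their conclusion is sharper than ours. We know of no earlier saturation theorem covering all symmetric pairs.

Our proof has two parts. The first adapts to the automorphism $\theta$ a method of Kapovich, Leeb and Millson \cite{KLM1,KLM2}, who close polygons in a building by finding a fixed vertex of a simplicial $1$-Lipschitz map. (Maps of this kind, twisted by a Frobenius, were used by Cornut \cite{C2}.) In \cite{KM} the passage from a polygon to a representation goes through the path model and costs a second dilation. The second part of our proof makes this passage without any loss. Kumar's refinement \cite{Ku} of the PRV conjecture turns the polygon into an operator with a nonzero eigenvalue. Because we close the polygon over a function field, the eigenvalue is rational, and by normality it is regular.

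\medskip
The paper is arranged as follows. Section \ref{general} fixes notation and defines twisted polygons. Section \ref{precise} states a geometric theorem and the general form of Theorem \ref{intro}. In section \ref{busemann} an invariant section is shown to give an inequality for Busemann functions. In section \ref{closing} this inequality produces a polygon, and in section \ref{eigen} the polygon produces an invariant section of small degree. The proofs are assembled in section \ref{proofs}, and section \ref{sharp} discusses sharpness.

\section{Notation and definitions}\label{general}

\subsection{Algebra}\label{algebra}

Except in Theorem \ref{main} and in sections \ref{proofs} and \ref{sharp}, we assume that
\begin{equation}\label{standing}
\hbox{$G$ is simply connected, $\g$ is simple, and $\theta$ has finite order $m$.}
\end{equation}
We use two theorems of Steinberg. A semisimple automorphism of a connected linear algebraic group stabilizes a Borel subgroup and a maximal torus in it \cite[Theorem 7.5]{St}. If the group is semisimple and simply connected, then the fixed point group is connected and reductive \cite[\S8]{St}. Thus $H=G^\theta$. Fix a $\theta$-stable Borel subgroup $B$ and a $\theta$-stable maximal torus $T\subset B$. Then $T_H=(T^\theta)^\circ$ is a maximal torus and $B_H=(B^\theta)^\circ$ is a Borel subgroup of $H$ \cite[Th\'eor\`eme 1.8]{DM}.

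Let $\La=X^*(T)$ be the weight lattice, $Q\subset\La$ the root lattice, $W$ the Weyl group, $\omega_1,\dots,\omega_r$ the fundamental weights and $\rho$ their sum. The Killing form gives an inner product $(\ ,\ )$ on $\A=\La\otimes\RR$, and we use it to identify $X_*(T)\otimes\RR$ with $\A$. Let $\De\subset\A$ be the closed dominant chamber. The automorphism $\theta$ acts isometrically on $\A$ by $\theta\chi=\chi\circ\theta^{-1}$, and it permutes the $\omega_i$. For $x\in\A$, let $P_x\supset T$ be the parabolic subgroup whose roots are the $\al$ with $(\al,x)\ge0$.

For $\la\in\La\cap\De$ we regard $X_\la=G/P_\la$ as a variety of lines in $V_\la$, namely the orbit of the highest weight line. We write $L_\la$ for the dual of its tautological line bundle. For $a\geq 1$ we have $X_{a\la}=X_\la$ and $L_{a\la}=L_\la^{a}$, and $H^0(X_\la,L_\la^a)=V_{a\la}^*$.

\subsection{The vectorial building}

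Let $F$ be a field containing $\CC$. The \emph{vectorial building} $\B_F$ consists of the symbols $g\cdot x$, with $g\in G(F)$ and $x\in\A$. We identify $g\cdot x$ with $g'\cdot x'$ if there is $n\in N_G(T)$ such that $x'=nx$ and $g^{-1}g'n\in P_x(F)$. The sets $g\cdot\A$ are the \emph{apartments}, and the sets $g\cdot\De$ are the \emph{chambers}. All of them contain the point $o=1\cdot0$. The space $\B_F$ is the Euclidean cone over the Tits building of $G(F)$. We need the following standard facts; see \cite[II.3.14, II.10A]{BH} and \cite{C1}.

\begin{enumerate}
\item[(B1)] $\B_F$ carries a complete ${\rm CAT}(0)$ metric $d$ for which each apartment is isometric to $\A$. The group $G(F)$ acts by isometries, and so does $\theta$, by $\theta(g\cdot x)=\theta(g)\cdot\theta x$. For $s>0$ the homothety $g\cdot x\mapsto g\cdot sx$ multiplies distances by $s$.
\item[(B2)] Any two chambers lie in a common apartment. For $x\in\A$ we have $\B_F=P_x(F)\cdot\A$. For a field extension $F'/F$, the map $\B_F\to\B_{F'}$ is an isometric embedding.
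\item[(B3)] If $F$ is algebraically closed, the apartment $g\cdot\A$ is the fixed point set of the torus $T'=gTg^{-1}$. It is canonically identified with $X_*(T')\otimes\RR$.
\end{enumerate}

Each point $y$ can be written as $g\cdot y^+$ with a unique $y^+\in\De$. We call $y$ \emph{integral} if $y^+\in\La$. For $\la\in\La\cap\De$, the points with $y^+=\la$ form the set $G(F)/P_\la(F)=X_\la(F)$. Thus an integral point $y$ determines a line
$$
\ell_y\subset V_{y^+}\otimes F,
$$
and $\ell_{gy}=g\ell_y$. If $y\in\La\subset\A$, then $\ell_y$ is the weight space of the extremal weight $y$.

Put $|y|=d(o,y)$. For $y,z\in\B_F$ define
$$
\<y,z\>=\tfrac12\bigl(|y|^2+|z|^2-d(y,z)^2\bigr),
$$
and let $y+z$ be the image of the midpoint of $y$ and $z$ under the homothety of ratio $2$. In any apartment containing $y$ and $z$, these are the usual inner product and the usual sum. The sum is compatible with homotheties and with $\theta$, and a sum of integral points is integral. It is not associative.

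\begin{lemma}\label{basic}
Fix $z\in\B_F$.
\begin{enumerate}
\item[(a)] The function $y\mapsto\<y,z\>$ is concave and $|z|$-Lipschitz.
\item[(b)] The map $\phi_z:y\mapsto y+z$ is $1$-Lipschitz and moves each point by the distance $|z|$. Moreover $|y+z|^2=|y|^2+2\<y,z\>+|z|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $z\neq o$. Computing in an apartment, we find
$$
\<y,z\>=|z|\lim_{s\to\infty}\bigl(s|z|-d(y,sz)\bigr).
$$
So $\<\cdot,z\>$ is $-|z|$ times a Busemann function. Distance functions on a ${\rm CAT}(0)$ space are convex and $1$-Lipschitz, and (a) follows. The ${\rm CAT}(0)$ inequality also shows that the midpoints of $[y,z]$ and $[y',z]$ are at distance at most $d(y,y')/2$. This gives the first claim of (b). The others are read off in an apartment.
\end{proof}

\subsection{Twisted polygons}

\begin{defn}
Let $\xi_1,\dots,\xi_n\in\B_F$ be integral. A \emph{$\theta$-polygon with sides} $\xi_1,\dots,\xi_n$ is a sequence $y_0,\dots,y_n\in\B_F$ such that
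$$
y_i=y_{i-1}+\xi_i\quad(1\le i\le n),\qquad \theta y_n=y_0 .
$$
It is \emph{integral} if $y_0$, and hence every $y_i$, is integral.
\end{defn}

Equivalently, $y_0$ is a fixed point of the $1$-Lipschitz map
\begin{equation}\label{Phi}
\Phi=\theta\circ\phi_{\xi_n}\circ\dots\circ\phi_{\xi_1}.
\end{equation}

\section{Statements of results}\label{precise}

We first state a geometric theorem. Varieties are irreducible and defined over $\CC$.

\begin{theorem}\label{key}
Assume \eqref{standing}. Let $\la_1,\dots,\la_n$ be dominant weights of $G$ whose sum is trivial on $Z\cap H$. Let $Y$ be a normal projective $H$-variety, let $p_i:Y\to X_{\la_i}$ be $H$-equivariant morphisms, and put $L=\bigotimes_i p_i^*L_{\la_i}$.

If $H^0(Y,L^N)^H\ne0$ for some $N\ge1$, then $H^0(Y,L^a)^H\ne0$ for some $a$ with $1\le a\le a(G,\theta)$.
\end{theorem}

From it we deduce a saturation theorem with any number of tensor factors for each of the two groups.

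\begin{theorem}\label{main}
Let $G$ be any connected complex reductive group, $\theta$ a semisimple automorphism, and $H=(G^\theta)^\circ$. Let $\la_1,\dots,\la_n$ be dominant weights of $G$ and $\mu_1,\dots,\mu_l$ dominant weights of $H$. Put
$$
M_N=\bigotimes_{i=1}^n V_{N\la_i}\ \otimes\ \bigotimes_{j=1}^l V^H_{N\mu_j}.
$$
Assume that $Z\cap H$ acts trivially on $M_1$, and that $M_N^H\ne0$ for some $N\ge1$. Then:
\begin{enumerate}
\item[(i)] $M_k^H\neq0$ for $k=k(G,\theta)$.
\item[(ii)] If $\g$ is simple, then $M_a^H\ne0$ for some $a$ with $1\le a\le a(G,\theta)$.
\end{enumerate}
\end{theorem}

Theorem \ref{intro} is the case $n=l=1$, with $V^H_{\mu_1}$ dual to $V^H_\mu$. Other choices cover further pairs. For example, $n=1$ and $l=2$ give the factor $2$ for the diagonal subgroup ${\rm SO}_q\subset{\rm SO}_q\times{\rm SO}_{q+1}$.

\medskip
Throughout sections \ref{busemann}--\ref{eigen} we work in the setting of Theorem \ref{key}, and $F=\CC(Y)$ is the function field of $Y$. We write $q\in Y(F)$ for the generic point, and put
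$$
\xi_i=p_i(q)\in X_{\la_i}(F)\subset\B_F .
$$

\section{Invariant sections and Busemann functions}\label{busemann}

Let $\bar F$ be an algebraic closure of $F$. For $z\in\B_{\bar F}$ set
$$
S(z)=\sum_{j=1}^m\sum_{i=1}^n\<\theta^j\xi_i,z\> .
$$

\begin{prop}\label{slope}
If $H^0(Y,L^N)^H\ne0$ for some $N\ge1$, then $S(z)\le0$ for all $z\in\B_{\bar F}$.
\end{prop}

The proof combines the easy direction of the Hilbert--Mumford criterion with the uniqueness argument of Kempf \cite{Ke}. By (B3), a cocharacter of a maximal torus of $G_{\bar F}$ defines a point of $\B_{\bar F}$, which we denote by the same letter.

\begin{lemma}\label{HM}
Under the hypothesis of Proposition \ref{slope}, every cocharacter $z$ of $H_{\bar F}$ satisfies $\sum_i\<\xi_i,z\>\le0$.
\end{lemma}

\begin{proof}
Let $v_i$ span $\ell_{\xi_i}$. We claim that all weights of $z$ occurring in $v_i$ are at least $\<\xi_i,z\>$. The claim is invariant under $G(\bar F)$, so in proving it we may suppose that $z\in\A$. By (B2), $\xi_i=p\cdot x$ with $p\in P_z(\bar F)$ and $x\in\La$. Since $p$ fixes the point $z$, we have $\<\xi_i,z\>=(x,z)$. The vector $p^{-1}v_i$ has $z$-weight $(x,z)$, and $P_z$ does not lower $z$-weights. This proves the claim.

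The total space of $L^{-1}$ is a closed subvariety of $Y\times\bigotimes_iV_{\la_i}$. A nonzero invariant section of $L^N$ is an $H$-invariant regular function $f$ on this total space. It vanishes on the zero section. It does not vanish at $(q,v)$, where $v=v_1\otimes\dots\otimes v_n$, because $q$ is the generic point.

Suppose that $\sum_i\<\xi_i,z\>>0$. Then $z(t)v\to0$ as $t\to0$, by the claim, and $z(t)q$ has a limit because $Y$ is projective. So $z(t)(q,v)$ tends to a point of the zero section. This is impossible, since $f$ has a constant nonzero value along the orbit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{slope}]
The function $S$ is $\theta$-invariant and positively homogeneous. By Lemma \ref{basic}(a) it is continuous and concave. Suppose that it takes a positive value. Then $\{S\ge1\}$ is a nonempty closed convex $\theta$-stable set. It contains a unique point $z$ nearest to $o$, and so $\theta z=z$.

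The stabilizer of $z$ in $G_{\bar F}$ is a $\theta$-stable parabolic subgroup. By Steinberg's theorem it contains a $\theta$-stable maximal torus $T'$. By (B3), $z$ is a $\theta$-fixed vector of $X_*(T')\otimes\RR$. Rational vectors are dense among the $\theta$-fixed vectors, so there is a $\theta$-fixed $z'\in X_*(T')$ with $S(z')>0$. But $z'$ is a cocharacter of $H_{\bar F}$, and $S(z')=m\sum_i\<\xi_i,z'\>$. This contradicts Lemma \ref{HM}.
\end{proof}

\section{Closing a twisted polygon}\label{closing}

\subsection{The existence statement}

It is essential that the polygon in the next proposition is defined over $F$ itself.

\begin{prop}\label{polygon}
Suppose that $S\le0$ on $\B_F$. Then for some $a$ with $1\le a\le a(G,\theta)$ there is an integral $\theta$-polygon in $\B_F$ with sides $a\xi_1,\dots,a\xi_n$.
\end{prop}

Let $\Phi:\B_F\to\B_F$ be the map \eqref{Phi}, and put $\Psi=\Phi^m$. We have $\theta\phi_\xi\theta^{-1}=\phi_{\theta\xi}$ and $\theta^m=1$. Therefore
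$$
\Psi=\phi_{\zeta_{mn}}\circ\dots\circ\phi_{\zeta_1},
$$
where $\zeta_1,\dots,\zeta_{mn}$ are the points $\theta^j\xi_i$, listed in a suitable order.

\begin{lemma}\label{displacement}
If $S\le0$ on $\B_F$, then $\inf_{y\in\B_F} d(y,\Psi y)=0$.
\end{lemma}

\begin{proof}
Given $y$, put $u_0=y$ and $u_j=u_{j-1}+\zeta_j$. By Lemma \ref{basic}, $d(y,u_{j-1})\le\sum_{i<j}|\zeta_i|$, and
$$
|u_j|^2-|u_{j-1}|^2\ \le\ 2\<y,\zeta_j\>+2|\zeta_j|\sum_{i<j}|\zeta_i|+|\zeta_j|^2 .
$$
Let $C=(\sum_j|\zeta_j|)^2$. Summing over $j$ gives
\begin{equation}\label{growth}
|\Psi y|^2\le|y|^2+2S(y)+C\le|y|^2+C .
\end{equation}
For $s>1$ the map $y\mapsto s^{-1}\Psi y$ is a strict contraction of a complete metric space. So there is a point $y$ with $\Psi y=sy$. By \eqref{growth}, $(s^2-1)|y|^2\le C$, whence
$$
d(y,\Psi y)^2=(s-1)^2|y|^2\le C\,\frac{s-1}{s+1}.
$$
Now let $s\to1$.
\end{proof}

\subsection{A triangulation of the building}

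The hyperplanes $\{x:\al^\vee(x)=j\}$, where $\al^\vee$ is a coroot and $j\in\ZZ$, triangulate $\A$. The triangulation is invariant under $W\ltimes\La$ and under $\theta$. The faces of $\De$ are subcomplexes. Transporting by $G(F)$, we therefore obtain a $\theta$-invariant triangulation of $\B_F$ in which all chambers and apartments are subcomplexes.

The reflections in these hyperplanes generate $W\ltimes Q$. A strict fundamental domain for this group is the simplex $\mathbf a$ with vertices
$$
0,\quad \omega_1/n_1,\quad\dots,\quad\omega_r/n_r ,
$$
where the $n_i$ are as in \eqref{defa}. Define $\tau:\B_F\to\mathbf a$ by letting $\tau(y)$ be the point of $\mathbf a$ in the $W\ltimes Q$-orbit of $y^+$. Then $\tau$ maps each simplex isometrically onto a face of $\mathbf a$. The group $\La/Q$ acts by translations on $\A/(W\ltimes Q)=\mathbf a$. We write $[\chi]$ for the isometry of $\mathbf a$ given by $\chi\in\La$. The automorphism $\theta$ also acts on $\mathbf a$, and $\theta[\chi]\theta^{-1}=[\theta\chi]$.

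\begin{lemma}\label{types}
The map $\Phi$ sends each simplex isometrically onto a simplex. There is $\delta\in\La$ such that
$$
\tau\circ\Phi=[\delta]\,\theta\,[\delta]^{-1}\circ\tau .
$$
In particular $\tau\circ\Psi=\tau$.
\end{lemma}

\begin{proof}
A simplex lies in a chamber, and so, by (B2), in an apartment containing $\xi_i$. On that apartment $\phi_{\xi_i}$ is the translation by a weight $w\la_i$ with $w\in W$, and $w\la_i\equiv\la_i$ modulo $Q$. This proves the first assertion and shows that $\tau\circ\phi_{\xi_i}=[\la_i]\circ\tau$. Since $\tau$ commutes with $\theta$, we get $\tau\circ\Phi=\theta[\la]\circ\tau$, where $\la=\sum_i\la_i$.

The character group of $Z$ is $\La/Q$, and $Z\cap H=Z^\theta$. The characters which are trivial on $Z^\theta$ form the image of $\theta^{-1}-1$ on $\La/Q$. By hypothesis, then, $\la\equiv\theta^{-1}\delta-\delta$ modulo $Q$ for some $\delta\in\La$. Hence $\theta[\la]=[\delta]\theta[\delta]^{-1}$. The last assertion follows from $\theta^m=1$.
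\end{proof}

\subsection{Proof of Proposition \ref{polygon}}

\emph{Step 1: $\Psi$ has a fixed point.}
For a vertex $v$, let $b_v:\B_F\to[0,1]$ be the barycentric coordinate at $v$. All maximal simplices are isometric to $\mathbf a$, and every geodesic segment lies in an apartment. So the functions $b_v$ have a common Lipschitz constant $c$.

By Lemma \ref{displacement} there is a point $y$ with $d(y,\Psi y)<1/(c(r+1))$. Some vertex $v$ has $b_v(y)\ge1/(r+1)$, and then $b_v(\Psi y)>0$. On the other hand $b_{\Psi v}(\Psi y)=b_v(y)>0$, by Lemma \ref{types}. Thus $v$ and $\Psi v$ are vertices of one simplex. They have the same image under $\tau$, so they are equal.

\smallskip
\emph{Step 2: $\Phi$ has a fixed point.}
The fixed point set of the $1$-Lipschitz map $\Psi$ is closed and convex, and it is nonempty by Step 1. It is preserved by $\Phi$. On it $\Phi$ has the $1$-Lipschitz inverse $\Phi^{m-1}$, and is therefore an isometry of finite order. A finite group of isometries of a complete ${\rm CAT}(0)$ space fixes a point \cite[II.2.8]{BH}.

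\smallskip
\emph{Step 3: clearing the denominator.}
By Lemma \ref{types}, $\Phi$ maps the smallest simplex containing a fixed point isometrically onto itself. Choose an orbit of $\Phi$ on the vertices of this simplex, and let $y$ be its barycenter. Then $\Phi y=y$. Again by Lemma \ref{types}, the point $x=[\delta]^{-1}\tau(y)$ is the barycenter of a $\theta$-orbit of vertices of $\mathbf a$.

If this orbit is $\{0\}$, put $a=1$. Otherwise it is $\{\omega_i/n_i:i\in O\}$ for a $\theta$-orbit $O$ of simple roots, on which $n_i$ is constant. In that case
$$
x=\frac1a\sum_{i\in O}\omega_i,\qquad\hbox{where } a=\sum_{i\in O}n_i .
$$
In both cases $a\le a(G,\theta)$ and $ax\in\La$. Since $y^+\in Wx+\La$, the point $ay$ is integral. The fixed point $y$ defines a $\theta$-polygon with sides $\xi_1,\dots,\xi_n$. Its image under the homothety of ratio $a$ is the polygon we want. \qed

\section{From polygons to invariant sections}\label{eigen}

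\subsection{The operator attached to a side}

We use Kostant's strengthened form of the Parthasarathy--Ranga Rao--Varadarajan conjecture, proved by Kumar; see also Mathieu \cite{Ma}.

\begin{theorem}[{\cite[Theorem 2.10]{Ku}}]\label{PRV}
Let $\eta,\la$ be dominant weights and let $w\in W$. Let $v_\eta\in V_\eta$ and $v_{w\la}\in V_\la$ be nonzero vectors of weights $\eta$ and $w\la$. Then the irreducible representation with extremal weight $\eta+w\la$ occurs exactly once in the $G$-submodule of $V_\eta\otimes V_\la$ generated by $v_\eta\otimes v_{w\la}$.
\end{theorem}

In terms of the building it has the following consequence.

\begin{lemma}\label{side}
Let $y,\xi\in\B_F$ be integral and let $y'=y+\xi$. There is a $G$-equivariant $\CC$-linear map
$$
\pi:V_{y^+}\otimes V_{\xi^+}\to V_{y'^+}
$$
whose $F$-linear extension maps $\ell_y\otimes\ell_\xi$ onto $\ell_{y'}$.
\end{lemma}

\begin{proof}
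The extension of any such $\pi$ is $G(F)$-equivariant. By (B2) we may therefore assume that $y=\eta\in\De$ and $\xi=w\la\in\A$. Theorem \ref{PRV} and complete reducibility give a map $\pi$ which is nonzero on the submodule generated by $v_\eta\otimes v_{w\la}$. It is then nonzero on the generator. The image of the generator has weight $\eta+w\la=y'$, so it spans $\ell_{y'}$.
\end{proof}

\subsection{The eigenvalue}

\begin{prop}\label{section}
If $\B_F$ contains an integral $\theta$-polygon with sides $a\xi_1,\dots,a\xi_n$, then $H^0(Y,L^a)^H\ne0$.
\end{prop}

\begin{proof}
Let $y_0,\dots,y_n$ be the polygon and put $\eta_i=y_i^+$. Lemma \ref{side} provides $G$-equivariant maps
$$
\pi_i:V_{\eta_{i-1}}\otimes V_{a\la_i}\to V_{\eta_i},\qquad
\pi_i(\ell_{y_{i-1}}\otimes\ell_{a\xi_i})=\ell_{y_i}.
$$
Since $\theta y_n=y_0$, we have $\theta\eta_n=\eta_0$. So there is a linear isomorphism $J:V_{\eta_n}\to V_{\eta_0}$ with $J(gu)=\theta(g)J(u)$ for all $g\in G$. It takes the highest weight line to the highest weight line, and hence $\ell_{y_n}$ to $\ell_{\theta y_n}=\ell_{y_0}$. Moreover, $J$ is $H$-equivariant.

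Define a $\CC$-linear map $A:\bigotimes_iV_{a\la_i}\to{\rm End}(V_{\eta_0})$ by
$$
A(v_1\otimes\dots\otimes v_n)=J\circ\pi_n(\,\cdot\otimes v_n)\circ\dots\circ\pi_1(\,\cdot\otimes v_1).
$$
It is $H$-equivariant, with $H$ acting on endomorphisms by conjugation. Now $L^{-a}$ is an $H$-stable line subbundle of the trivial bundle $Y\times\bigotimes_iV_{a\la_i}$. Restricting $A$ to it, we obtain an $H$-invariant section of $L^a\otimes{\rm End}(V_{\eta_0})$. Its characteristic polynomial has the form
\begin{equation}\label{charpoly}
X^D+c_1X^{D-1}+\dots+c_D,\qquad c_j\in H^0(Y,L^{aj})^H,
\end{equation}
where $D=\dim V_{\eta_0}$.

The generic fiber of $L^{-a}$ is the $F$-line $\bigotimes_i\ell_{a\xi_i}$. If $v$ is a nonzero vector in it, then $A(v)$ maps $\ell_{y_0}$ onto itself. So $A(v)$ acts on $\ell_{y_0}$ by a scalar $e(v)\in F^\times$, which depends $F$-linearly on $v$. In other words, $e$ is a nonzero rational section of $L^a$, and it is a root of \eqref{charpoly}.

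On an affine open subset of $Y$ over which $L$ is trivial, $e$ is a rational function satisfying a monic equation with regular coefficients. Since $Y$ is normal, $e$ is regular there. Thus $e\in H^0(Y,L^a)$. Finally, the $c_j$ are $H$-invariant, so the $H$-orbit of $e$ consists of roots of \eqref{charpoly} and is finite. Since $H$ is connected, $e$ is $H$-invariant.
\end{proof}

\section{Proofs of Theorems \ref{key} and \ref{main}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{key}]
By Proposition \ref{slope} and (B2), $S\le0$ on $\B_F$. Proposition \ref{polygon} gives an integral $\theta$-polygon with sides $a\xi_1,\dots,a\xi_n$, where $1\le a\le a(G,\theta)$. Now apply Proposition \ref{section}.
\end{proof}

To deduce Theorem \ref{main} we must express the line bundles on $H/B_H$ in terms of $G$, without dilating the weight.

\begin{lemma}\label{extend}
Assume \eqref{standing}, and let $\mu$ be a dominant weight of $H$. There is $\chi\in\La$ with $\chi|_{T_H}=\mu$ such that $B_H$ stabilizes the line $\ell_\chi\subset V_{\chi^+}$.
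\end{lemma}

\begin{proof}
Choose any $\chi_0\in\La$ which restricts to $\mu$. Restriction identifies the fixed subspace $\A^\theta$ with $X^*(T_H)\otimes\RR$, and under this identification the restriction of $x\in\A$ is its orthogonal projection $\bar x$ to $\A^\theta$. The inner product on $\A^\theta$ comes from the Killing form of $\g$, so it is invariant under the Weyl group of $H$.

For small $\epsilon>0$ the vector $x=\bar\chi_0+\epsilon\rho$ is regular and $\theta$-fixed, and $\bar\chi_0$ lies in the closure of its Weyl chamber. Thus $B'=P_x$ is a $\theta$-stable Borel subgroup. We claim that $B_H\subset B'$.

Let $\beta\in\A^\theta$ be a positive root of $H$. Its root space lies in the sum of the root spaces $\g_\al$ with $\bar\al=\beta$. At least one such $\al$ is positive, because $B_H\subset B$; hence $(\beta,\rho)>0$. Also $(\beta,\bar\chi_0)\ge0$, because $\mu$ is dominant. So every $\al$ with $\bar\al=\beta$ satisfies $(\al,x)=(\beta,x)>0$. This proves the claim.

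Let $\omega_i'$ and $\al_i'^\vee$ be the fundamental weights and the simple coroots of $B'$. They are permuted by $\theta$. For each orbit $O$ choose an index $i(O)\in O$, and put
$$
c_O=\sum_{i\in O}\al_i'^\vee(\chi_0)=\sum_{i\in O}\al_i'^\vee(\bar\chi_0).
$$
The first expression is an integer and the second is nonnegative. Weights $\omega_i'$ in the same orbit have the same restriction to $T_H$. Therefore $\chi=\sum_Oc_O\,\omega'_{i(O)}$ restricts to $\mu$. It is dominant for $B'$, so $B'$ stabilizes $\ell_\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the Borel--Weil theorem, $M_N^*=H^0(Y,L^N)$ for a line bundle $L$ on a product $Y$ of flag varieties of $G$ and $H$. As $H$ is reductive, $M_N^H\ne0$ if and only if $H^0(Y,L^N)^H\ne0$. Taking powers of a section shows that $M_N^H\ne0$ implies $M_{jN}^H\ne0$ for all $j\ge1$. In particular, (ii) implies (i) when $\g$ is simple.

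\smallskip
\emph{Case 1: \eqref{standing} holds.}
Let $\chi_j$ be attached to $\mu_j$ by Lemma \ref{extend}. Then $hB_H\mapsto h\ell_{\chi_j}$ is an $H$-equivariant morphism $H/B_H\to X_{\chi_j^+}$. The pullback of $L_{\chi_j^+}^N$ has $(V^H_{N\mu_j})^*$ as its space of sections. So we may take
$$
Y=X_{\la_1}\times\dots\times X_{\la_n}\times(H/B_H)^l ,
$$
with $L$ built as in Theorem \ref{key} from the $n+l$ weights $\la_i$ and $\chi_j^+$. The group $Z\cap H$ is central in $H$, so it lies in $T_H$, and $\chi_j^+$ agrees with $\mu_j$ on it. Hence $\sum_i\la_i+\sum_j\chi_j^+$ is trivial on $Z\cap H$. Theorem \ref{key} gives (ii).

\smallskip
\emph{Case 2: $G$ is simply connected and $\g$ is simple.}
The Zariski closure $\Gamma$ of the group generated by $\theta$ is diagonalizable, and its identity component $\Gamma^\circ$ consists of inner automorphisms. Finitely many nontrivial characters of $\Gamma$ occur in $\g$. None of them takes the value $1$ at $\theta$. Elements of finite order are dense in $\theta\Gamma^\circ$, so we can choose one, $\theta'$, at which none of them takes the value $1$ either.

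Then $\theta$ and $\theta'$ have the same fixed subalgebra, and so they define the same group $H$. They also induce the same permutation of the simple roots. Case 1, applied to $\theta'$, gives (ii).

\smallskip
\emph{Case 3: $G=G_1\times\dots\times G_c$ is simply connected and $\theta$ permutes its simple factors cyclically.}
The homomorphism
$$
G_1\to G,\qquad g\mapsto g\,\theta(g)\cdots\theta^{c-1}(g)
$$
identifies $G_1^{\theta^c}$ with $H$, and maps the center of $G_1$ into $Z$. The pullback of $V_{N\la_i}$ is a tensor product of $c$ irreducible representations of $G_1$, whose highest weights are $N$ times fixed weights. Thus (i) follows from Case 2 for $(G_1,\theta^c)$, with $cn$ weights in place of $n$.

\smallskip
\emph{Case 4: $G$ is arbitrary.}
Let $\widetilde G$ be the simply connected cover of the derived group. The automorphism $\theta$ lifts to it; put $\widetilde H=\widetilde G^\theta$. The group $H$ is generated by the image of $\widetilde H$ and by $(Z^\theta)^\circ$. The latter acts trivially on every $M_N$, by hypothesis, so $M_N^H=M_N^{\widetilde H}$. The representations $V_{N\la_i}$ and $V^H_{N\mu_j}$ remain irreducible under $\widetilde G$ and $\widetilde H$, and $Z(\widetilde G)\cap\widetilde H$ maps into $Z\cap H$. We may therefore assume that $G=\widetilde G$. Then (ii) is Case 2.

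For (i), write $G$ as a product of $\theta$-stable groups of the kind treated in Case 3. The group $H$ decomposes accordingly, and $M_N^H$ is the tensor product of the corresponding spaces for the factors. The constant of each factor divides $k(G,\theta)$. This proves (i).
\end{proof}

\section{Remarks on sharpness}\label{sharp}

\subsection{The factor $2$}

Let $G$ be simply connected and simple, and let $\theta$ be a Chevalley involution, so that $(G,H)$ is the split symmetric pair. By the Cartan--Helgason theorem \cite[Chapter V, Theorem 4.1]{He}, $V_\la^H\ne0$ if and only if $\la\in2\La$. Let $\la$ be the highest root. The pair $(\la,0)$ is admissible, and $\la\notin2\La$ unless $G$ is of type $C_n$ (including $A_1$ and $B_2$). In all other types, therefore, $r_{N\la}(0)\neq0$ exactly when $N$ is even. Together with Corollary \ref{symmetric} this gives:

\begin{cor}
For the split symmetric pairs of types $A_n$ $(n\ge2)$, $B_n$ $(n\ge3)$ and $D_n$ $(n\ge4)$, the saturation factors are precisely the even positive integers. This applies in particular to ${\rm SO}_n\subset{\rm SL}_n$ for $n\ge3$.
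\end{cor}

\subsection{The constants in Theorem \ref{key}}

For every simple $G$ and a suitable inner $\theta$, each value $a\le a(G,\theta)$ is needed in Theorem \ref{key}. Let $\theta$ be conjugation by a regular element of finite order in $T$, so that $H=T$. If $1<a\le a(G,\theta)$, then $a$ is a coefficient of the highest root. Deleting the corresponding node from the extended Dynkin diagram gives a connected semisimple subgroup $G'\supset T$ whose root lattice $Q'$ satisfies $Q/Q'\cong\ZZ/a\ZZ$.

Let $\chi\in Q$ generate $Q/Q'$, and let $\la\in Q'$ be a large multiple of $\rho$. Take $Y=G'/(G'\cap B)$, with its inclusion in $X_\la$ and with the constant map to the point $\ell_\chi$ of $X_{\chi^+}$. Then $H^0(Y,L^N)^T\ne0$ if and only if $-N\chi$ is a weight of $V^{G'}_{N\la}$. For large $\la$ this happens exactly when $a$ divides $N$. Any improvement of Theorem \ref{intro} that applies to all inner automorphisms must therefore use more about $Y$ than its normality.

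\subsection{Other subgroups}

Some hypothesis on $H$ is necessary. Let $G={\rm GL}_3$ and
$$
H=\{{\rm diag}(t,t^{-j},t^{-j-1}):t\in\CC^\times\},\qquad j\ge1 .
$$
Then $Z\cap H$ is trivial, so every pair of weights is admissible. The least $N\ge1$ for which ${\rm Sym}^N\CC^3$ has a nonzero $H$-invariant vector is $j+1$. Hence every saturation factor for $(G,H)$ exceeds $j$.

\end{document}
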